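\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}{Corollary}
\renewcommand{\thecorollaryA}{\Alph{corollaryA}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}

\title[Multiplicity estimates for nonlinear difference equations]
{Multiplicity estimates for solutions of nonlinear Mahler and
$q$-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the order of vanishing of a polynomial along power series solutions
of algebraic Mahler, $q$-difference and shift equations of any order and
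degree. The bound has the optimal exponent, and needs no hypothesis on the
degree of the equations or on their invariant subvarieties. One argument,
which ends in a descent on a Newton polygon of bounded height, covers the
three cases.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{multiplicity estimate} for power series $f_1,\dots,f_n$ is an upper
bound for the order of $Q(x,f_1,\dots,f_n)$ in terms of the degrees of the
polynomial $Q(x,y)$. Such bounds are a basic ingredient in proofs of algebraic
independence \cite{Nes,Nis,Ph98}. Let $d_x$ be the degree of $Q$ in $x$ and
$d_y$ its total degree in $y$. If the $f_i$ are algebraically independent over
$\C(x)$, linear algebra provides a nonzero $Q$ of order at least
$(d_x+1)\binom{d_y+n}{n}-1$. For $d_x\ge d_y$, the best one can hope for is
therefore
\begin{equation}\label{eq:opt}
 \ord Q(x,f)\le C\,(d_x+d_y+1)(d_y+1)^n .
\end{equation}

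In Mahler's method the series solve a system
\begin{equation}\label{eq:system}
 f_i(p(x))=\frac{A_i(x,f(x))}{A_0(x,f(x))},\qquad i=1,\dots,n,
\end{equation}
where $p$ is rational of order $\delta\ge2$ at $0$ and the $A_i$ are
polynomials of degree at most $D$ in $y$. Nishioka \cite{Nis}, for
$p=x^\delta$, and T\"opfer \cite{Top}, in general, proved an estimate when
$D^n<\delta$, with the exponent $n$ replaced by
\[
 \frac{n\log\deg p}{\log\delta-n\log D}.
\]
Their hypothesis already excludes a B\"ottcher function
$\beta(x^\delta)=R(\beta(x))$, for which $D\ge\delta$. Zorin \cite{Zor,Zor2}
obtained \eqref{eq:opt} for linear systems. For nonlinear ones he obtained it
under a hypothesis on the subvarieties invariant under the associated rational
map, modelled on Nesterenko's $D$-property \cite{Nes}. When $p=qx$, linear
systems are studied in \cite{AMV,Ber}. As far as we know, the validity of
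\eqref{eq:opt} for nonlinear systems has remained open in both settings (see
the introduction of \cite{Zor}). We prove it here, for implicit equations as
well.

One step of our proof has a parallel in another question. Cano Torres, Fortuny Ayuso
and Rib\'on \cite{CFR} bound the ramification of a solution of a first order
differential or $q$-difference equation by a descent on its Newton polygon. The
height of the polygon limits the number of steps. The steps that fail, the
\emph{dicritical} ones, are controlled by a residue, because a vertex can be
dicritical for only one co-slope. Our last step borrows this use of the height and has a similar
residue condition. It works on the Newton polygon of a
polynomial expanded around the solution, instead of that of the equation.

Specifically, let $p\in\C(x)$ be nonconstant with $p(0)=0$, and set
$\delta=\ord p$ and $\sigma f=f\circ p$. We always assume one of the following:
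\begin{itemize}
\item[(M)] $\delta\ge2$;
\item[(Q)] $\delta=1$ and $q=p'(0)$ is not a root of unity;
\item[(S)] $p=x/(1+x)$, the shift in the variable $1/x$.
\end{itemize}
Some restriction is needed: for $p=-x$, every even series solves $\sigma f=f$,
however lacunary it is. A series $f\in\C[[x]]$ is \emph{$\sigma$-algebraic} if
$G(x,f,\sigma f,\dots,\sigma^kf)=0$ for a nonzero polynomial $G$. For finitely
many such series $f_i$, the field generated over $\C(x)$ by all the
$\sigma^jf_i$, $j\ge0$, has finite transcendence degree.

\begin{theoremA}\label{thm:A}
Let $f_1,\dots,f_n\in\C[[x]]$ be $\sigma$-algebraic, and let $r$ be the
transcendence degree over $\C(x)$ of the field generated by all the
$\sigma^jf_i$. There is a constant $C$ such that every $Q\in\C[x,y]$ with
$Q(x,f)\ne0$ satisfies
\[
 \ord Q(x,f)\le C\,(d_x+d_y+1)(d_y+1)^r .
\]
\end{theoremA}

The series may diverge. For explicit systems we get:

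\begin{corollaryA}\label{cor:A}
Estimate \eqref{eq:opt} holds for every power series solution of
\eqref{eq:system} with $A_0(x,f)\neq0$, whatever the degrees of the $A_i$, and
for every $Q$ with $Q(x,f)\ne0$. The exponent $n$ may be replaced by the
transcendence degree of $\C(x,f)$ over $\C(x)$.
\end{corollaryA}

This covers any finite family of B\"ottcher functions with a common $\delta$,
or of Poincar\'e functions $f(qx)=R(f(x))$ with a common multiplier $q$ that is
not a root of unity.

Theorem \ref{thm:A} follows from a statement about algebraic curves. Call
$f=(f_1,\dots,f_r)$, with $r\geq1$ and $f_i\in x\C[[x]]$, a
\emph{$\sigma$-basis} if the $f_i$ are algebraically independent over $\C(x)$
and each $\sigma f_i$ is algebraic over $\C(x,f)$. Let $e(V)$ be the total
contact of a curve $V$ with the graph of $f$ (Section \ref{sec:curves}). Embed
$\C^{1+r}$ in $\PP^1\times\PP^r$, and measure degrees with
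$\mathcal O(\omega,1)$, for an integer $\omega\ge1$.

\begin{theoremA}\label{thm:B}
Let $f$ be a $\sigma$-basis. There is a constant $C$, independent of $\omega$
and $d$, such that
\[
 e(V)\le C\,d\,\deg V
\]
for every irreducible curve $V\subset\C^{1+r}$ on which some nonzero polynomial
with $d_x\le\omega d$ and $d_y\le d$ vanishes.
\end{theoremA}

We do not make the constants explicit. Besides \cite{CFR}, the proof draws on
the following ideas. Passing from a polynomial of large order to a curve of
large contact is Philippon's transference principle \cite{Ph11}, on which
Zorin's work rests. Contact is measured by a Samuel multiplicity, as in
Binyamini \cite{Bin}. The ratio that we maximise is a version of the
$s$-invariant of Cutkosky, Ein and Lazarsfeld \cite{CEL}. Our use of Hilbert
functions is in the spirit of Chardin and Philippon \cite{CP}. The new step is
Proposition \ref{pro:transfer}. It replaces the given polynomial by one whose
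Newton polygon has \emph{bounded} height, so that the descent is finite and
invariant subvarieties never have to be studied.

\section{Notation and preliminary results}
Write $K_e=\C((x^{1/e}))$, $K=K_1$ and $\K=\bigcup_eK_e$. We extend $\sigma$ to
$\K$ by choosing a logarithm of the leading coefficient of $p$, equal to $0$ in
case (S). Then $\ord\sigma a=\delta\ord a$. If $\delta=1$, then $\sigma$ is an
automorphism of every $K_e$.

Until the end of Section \ref{sec:main} we fix a $\sigma$-basis $f$ and put
$N=r+1$. As $\sigma$ is injective and $x$ is algebraic over $\C(p)$, the
$\sigma f_i$ are algebraically independent over $\C(x)$. Hence each $f_i$ is
algebraic over $\C(x,\sigma f)$.

\begin{definition}
A \emph{branch} is an element $v\in\K^r$. Its \emph{contact} is
$\rho(v)=\min_i\ord(v_i-f_i)$. For $P\in\C[x,y]$ we abbreviate $P(x,v)$ to
$P(v)$. The branch \emph{lies on} a variety $W\subset\C^N$, written $v\in W$,
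if $P(v)=0$ for all $P$ in the ideal $I(W)$.
\end{definition}

\subsection{The Newton polygon}
Set $z=y-f$. A polynomial $P\in\C[x,y]$ becomes an element of $\C[[x]][z]$ with
constant term $P(f)$. Therefore
\begin{equation}\label{eq:lip}
 \ord\big(P(v)-P(f)\big)\ge\rho(v)\qquad\text{if }\rho(v)>0 .
\end{equation}
The \emph{cloud} of $G=\sum a_\alpha z^\alpha\in K_e[[z]]$ is the set of points
$(\ord a_\alpha,|\alpha|)$. Its \emph{Newton polygon} is the convex hull of the
positive quadrants placed at those points. The \emph{element of co-slope $\mu$}
is the face on which $(\iota,j)\mapsto\iota+\mu j$ is minimal.

If this element reduces to the vertex $(\ord a_0,0)$, then $G$ has no zero with
$\ord z\ge\mu$. For a polynomial $P$, the cloud lies in $\iota\ge0$, so the
element of co-slope $\mu$ has height at most $\ord P(f)/\mu$.

\subsection{Degree and contact}\label{sec:curves}
Let $R_t$ be the space of polynomials with $d_x\le\omega t$ and $d_y\le t$,
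that is, of sections of $L^{t}$, where $L=\mathcal O(\omega,1)$. The degree of
a subvariety of $\C^N$ is the $L$-degree of its closure. In particular
$\deg\C^N=N\omega$. \emph{No constant below depends on $\omega$.}

A reduced curve $V$ is \emph{horizontal} if $x$ is nonconstant on each of its
components. Its branches form a finite Galois-stable subset of
$\overline{\C(x)}^{\,r}$, and every such subset arises in this way. If $h$ is
the absolute Weil height on $\PP^r(\overline{\C(x)})$, then
\begin{equation}\label{eq:deg}
 \deg V=\sum_{v\in V}\big(\omega+h(v)\big).
\end{equation}
B\'ezout's theorem, applied to the components on which $P\in R_t$ does not
vanish, gives
\begin{equation}\label{eq:liouville}
 \sum_{v\in V,\ \rho(v)>0,\ P(v)\ne0}\ord P(v)\le t\deg V .
\end{equation}

Let $W\subsetneq\C^N$ be irreducible. If $0\in W$, the ideal $(z_1,\dots,z_r)$
is primary to the maximal ideal of $\widehat{\mathcal O}_{W,0}$, because no
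nonzero polynomial vanishes at $f$. We let $e(W)$ be its Samuel multiplicity,
and set $e(W)=0$ if $0\notin W$. For an irreducible horizontal curve,
\[
 e(V)=\sum_{v\in V,\ \rho(v)>0}\rho(v).
\]
For any other irreducible curve, $e(V)$ is the usual multiplicity at $0$, so
$e(V)\le\deg V$.

\subsection{The action of the equation on branches}
\begin{lemma}\label{lem:T}
There are constants $c,C_0\ge1$ and $B\in K[[z]]^r$ with the following
properties.
\begin{enumerate}
\item $B(0)=0$, the linear part of $B$ is invertible, and the coefficients of
$z^\alpha$ in $B$ have order at least $-c|\alpha|$.
\item The map $Tv=f+B(\sigma(v-f))$ is defined and injective on the branches
with $\rho(v)\ge c$, and $\rho(Tv)\ge\delta\rho(v)-c$.
\item For each horizontal curve $V$ there is a horizontal curve $V'$, with
$\deg V'\le C_0\deg V$, that contains $Tv$ whenever $v\in V$ and
$\rho(v)\ge c$.
\end{enumerate}
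\end{lemma}
\begin{proof}
Let $G_i(x,w,u)$ be an irreducible polynomial with $G_i(x,\sigma f,f_i)=0$, and
let $\ell_i(x,w)$ be its leading coefficient in $u$. Neither $\ell_i$ nor
$\partial G_i/\partial u$ vanishes at $(x,\sigma f,f_i)$. Let $k$ be the order
of this derivative. Substitute $w=\sigma f+x^{2k}Z$ and $u=f_i+x^kU$, and divide
by $x^{2k}$. The implicit function theorem over $\C[[x]]$ then solves for $U$.

This gives $B_i$ with $G_i(x,\sigma f+z,f_i+B_i(z))=0$ and a bound on the
coefficients as in (1). The linear part of $B$ expresses the differentials
$df_i$ over $\C(x)$ in terms of the $d(\sigma f_i)$. Both families are bases,
so it is invertible. On branches of large contact, $B$ converges, and
$B(z)-B(z')$ is obtained from $z-z'$ by a small perturbation of this linear
part. Enlarging $c$, we get (1) and (2). We may also assume that
$\ell_i(x,\sigma v)\neq0$ when $\rho(v)\ge c$.

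For (3), the set $\{\sigma v: v\in V\}$ is defined over $\C(p)\subset\C(x)$, and
$h(\sigma v)=(\deg p)\,h(v)$. Let the branches of $V'$ be those $u$ for which
some $v\in V$ satisfies $\ell_i(x,\sigma v)\ne0$ and $G_i(x,\sigma v,u_i)=0$
for all $i$. This set is Galois-stable. Each $v$ contributes a bounded number
of points $u$. The height of a root is at most that of the vector of
coefficients, so $h(u)$ is at most a constant times $h(v)+1$. Now use
\eqref{eq:deg}.
\end{proof}

\subsection{An excursus on dicritical exponents}
Assume $\delta=1$ and write $\varphi=\sigma^{-1}$. For $G\in K_e[[z]]$ define
$G^\sharp=\varphi(G\circ B)$, where $\varphi$ acts on the coefficients. This is
a $\varphi$-semilinear ring endomorphism. Suppose that the coefficients of $G$
satisfy $\ord a_\alpha\ge-c'(|\alpha|+1)$. Then those of $G^\sharp$ satisfy the
same bound with $c'+c$ in place of $c'$. For $\rho(v)$ large in terms of $c'$,
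evaluation at $z=v-f$ gives
\begin{equation}\label{eq:sharp}
 G^\sharp(v)=\varphi\big(G(Tv)\big).
\end{equation}

We use one classical fact \cite[Chapters 6 and 12]{vdPS}. \emph{For
$x\mapsto x/(1+x)$, and for $x\mapsto qx$ with $q$ not a root of unity, every
difference module over $K$ has a full flag of submodules over some $K_e$.} It
applies to all of case (Q), since there $p$ is formally conjugate to $qx$.
Applied to the module $(z)/(z)^2$, it provides an integer $e$ and a linear
change of the $z_i$ over $K_e$ after which
\[
 z_i^\sharp=m_iz_i+\sum_{k>i}m_{ik}z_k+(\text{terms of degree}\ge2),
 \qquad m_i\in K_e^* .
\]
List the monomials by increasing degree and, within each degree, in decreasing
lexicographic order. Then
\begin{equation}\label{eq:triang}
 (z^\alpha)^\sharp=m^\alpha z^\alpha+(\text{later monomials}).
\end{equation}

The next lemma parallels the residue criterion of \cite{CFR}, for the equation
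$\varphi(u)=mu$. At most one exponent is dicritical for it.

\begin{lemma}\label{lem:residue}
For each $m\in K_e^*$ there is a number $n(m)$ such that
\[
 \ord\big(\varphi(u)/u-m\big)\le1
\]
for all $u\in K_e^*$ with $\ord u>n(m)$.
\end{lemma}
\begin{proof}
Put $n=\ord u\in\frac1e\mathbb Z$. In case (Q), the coefficient of $x^0$ in
$\varphi(u)/u$ is $q^{-n}$. In case (S), $\varphi(u)/u=1+nx+\cdots$, the omitted
terms having order greater than $1$. In both cases the indicated coefficient is
an injective function of $n$. Thus it agrees with the corresponding coefficient
of $m$ for at most one $n$.
\end{proof}

\begin{example}
Let $p=qx$, $r=1$ and $z^\sharp=mz$ with $m\in\C^*$. The polygon of $G=z-x^n$
has a side of co-slope $n$, and $G^\sharp-mG=(m-q^{-n})x^n$. The side has been
removed and the vertex at height zero survives, unless $q^{-n}=m$.
\end{example}

\section{Main result}\label{sec:main}
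This section proves Theorem \ref{thm:B}. We first show that a polygon of
bounded height cannot have many zeros along an orbit of $T$.

\begin{proposition}\label{pro:descent}
For each integer $\nu\ge1$ there are integers $\kappa(\nu)\ge1$ and
$\mu_0(\nu)\ge2(\kappa(\nu)+1)c$ with the following property. If
$\mu\ge\mu_0(\nu)$, $P\in\C[x,y]$, $\ord P(f)\le\nu\mu$ and $\rho(v)\ge\mu$,
then $P(T^jv)\ne0$ for some $0\le j\le\kappa(\nu)$.
\end{proposition}
\begin{proof}
\textbf{Case (M).} Lemma \ref{lem:T} gives $\rho(Tv)-c\ge2(\rho(v)-c)$. If
$2^{\kappa-1}>\nu$, then
\[
 \rho(T^\kappa v)\ge2^\kappa(\mu-c)>\nu\mu\ge\ord P(f),
\]
and $P(T^\kappa v)\ne0$ by \eqref{eq:lip}.

\textbf{Cases (Q) and (S).} Let $\kappa$ be the number of monomials in $z$ of
degree between $1$ and $\nu$, and let $s=\ord P(f)$. We write $O(1)$ for
quantities bounded in terms of $\nu$, $f$ and $\sigma$ alone. We work in the
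coordinates of \eqref{eq:triang}.

For $k=0,\dots,\kappa$ we construct a $K_e$-linear combination
$G_k=\sum a_\alpha z^\alpha$ of $P,P^\sharp,\dots,P^{\sharp k}$ such that:
\begin{itemize}
\item[(i)] $\ord a_\alpha\ge-O(1)(|\alpha|+1)$ for all $\alpha$;
\item[(ii)] $\ord a_0=s+O(1)$;
\item[(iii)] $\ord a_\alpha\ge s-O(1)$ for the first $k$ nonconstant monomials.
\end{itemize}
Take $G_0=P$. Given $G_k$, let $z^\beta$ be the next monomial and $a=a_\beta$.
If $a=0$ or $\ord(a_0/a)\le n(m^\beta)$, then $G_{k+1}=G_k$ works. Otherwise
put
\[
 b=m^\beta\varphi(a)/a,\qquad G_{k+1}=G_k^\sharp-bG_k .
\]
Since $\ord b=\ord m^\beta$, property (i) is preserved. With $u=a_0/a$, the new
constant term is
\[
 \varphi(a_0)-ba_0=a_0\,\frac{\varphi(a)}{a}
 \Big(\frac{\varphi(u)}{u}-m^\beta\Big).
\]
The last factor has order between $\min(0,\ord m^\beta)$ and $1$, by Lemma
\ref{lem:residue}. This gives (ii).

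By \eqref{eq:triang} and the choice of $b$, the part of $G_k$ from $z^\beta$
onwards contributes to $G_{k+1}$ only monomials later than $z^\beta$. The first
$k$ nonconstant terms of $G_k$ contribute, in degrees at most $\nu$,
coefficients of order at least $s-O(1)$. This gives (iii).

Now evaluate $G_\kappa$ at $v$, where $\ord z_i\ge\mu-O(1)$, with $\mu$ large.
By (iii), the terms with $1\le|\alpha|\le\nu$ have order at least $s+\mu-O(1)$.
By (i), those with $|\alpha|>\nu$ have order at least
$(\nu+1)\mu-O(1)\ge s+\mu-O(1)$. By (ii), the constant term dominates, so
$G_\kappa(v)\ne0$. But $G_\kappa(v)$ is a linear combination of the
$\varphi^j(P(T^jv))$, $0\le j\le\kappa$, by \eqref{eq:sharp}.
\end{proof}

\subsection{Curves of maximal contact}
Nothing in this subsection or the next one uses the operator $\sigma$. Fix
$\omega$ and $d\geq1$, and define
\[
 \tau=\sup\frac{e(V)}{\deg V},
\]
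where $V$ runs over the irreducible curves with $I(V)\cap R_d\ne0$. This number
is finite. Indeed, $\ord Q(f)$ is bounded for nonzero $Q$ in the
finite-dimensional space $R_d$, and \eqref{eq:lip} then bounds the contact of
every branch of $V$. Theorem \ref{thm:B} states that $\tau\le Cd$.

\begin{lemma}\label{lem:kleiman}
Let $W$ be irreducible of dimension $m\ge1$, with $I(W)\cap R_d\neq0$. There is
$P\in I(W)$ with $\ord P(f)\le\tau^m\deg W$.
\end{lemma}
\begin{proof}
We may assume $0\in W$. On the closure of $W$, blow up the ideal supported at
$0$ whose completion is $(z)$, and let $E$ be the exceptional divisor. The
class $\tau L-E$ is positive on contracted curves. On the strict transform of a
curve $V$, its degree is $\tau\deg V-e(V)\ge0$, where $e(V)=0$ for curves at
infinity. So the class is nef. By Kleiman's theorem, the top self-intersection
of a nef class is nonnegative \cite[Theorem 1.4.9]{Laz}. Since
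$(-E)^m=-e(W)$ \cite[\S1.6.B]{Laz}, we get
\[
 0\le(\tau L-E)^m=\tau^m\deg W-e(W).
\]

It remains to find $P\in I(W)$ of order at most $e(W)$. The ring
$A=\widehat{\mathcal O}_{W,0}$ is reduced and equidimensional. General linear
combinations $\zeta_1,\dots,\zeta_m$ of the $z_i$ generate a reduction of $(z)$
in $A$. Hence $A$ is a finite torsion-free $\C[[\zeta]]$-module of rank $e(W)$
\cite[\S14]{Mat}.

The characteristic polynomial $\chi(\zeta,X)$ of multiplication by $x$ is monic
of degree $e(W)$. Its coefficients lie in the normal ring $\C[[\zeta]]$, and
$\chi(\zeta,x)=0$ in $A$. Thus $\chi(\zeta,x)$ belongs to $I(W)\C[[x,z]]$, and
its restriction to $z=0$ has order at most $e(W)$. The same must hold for one
of the generators of $I(W)$.
\end{proof}

Let $H_W(t)$ be the dimension of the restriction of $R_t$ to $W$.

\begin{lemma}\label{lem:growth}
If $W$ is irreducible of dimension $m\ge1$ and $1\le a\le b$, then
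\[
 H_W(b)\ge\frac{(b/a)^m}{4^m\,m!}\,H_W(a).
\]
\end{lemma}
\begin{proof}
By Bertini's theorem, a general element of $R_{a+1}$ cuts on $W$ a reduced
divisor of degree $(a+1)\deg W$, which is irreducible if $m\ge2$. By B\'ezout's
theorem, an element of $R_a$ that is nonzero on $W$ cannot vanish on all of
this divisor. Repeat the argument $m$ times. For a general tuple
$G\in(R_{a+1})^m$, we find that every element of $R_a$ vanishing on
$W\cap\{G=0\}$ vanishes on $W$.

Fix such a general $G$. For general $w\in\C^m$, the same is true of $G-w$. Let
$\{u_j\}$ be a basis of $R_a|_W$, and suppose $\sum c_j(G)u_j=0$ on $W$, the
$c_j$ being polynomials. Then $\sum c_j(w)u_j$ vanishes on $W\cap\{G=w\}$, so
all the $c_j(w)$ are zero for general $w$. Therefore the products $G^\gamma u_j$
are linearly independent on $W$, and
\[
 H_W\big(a+k(a+1)\big)\ge\binom{k+m}{m}H_W(a)\ge\frac{(k+1)^m}{m!}H_W(a).
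\]
Take $k+1=\lfloor(b+1)/(a+1)\rfloor$, which is at least $b/(4a)$.
\end{proof}

\subsection{A Newton polygon of bounded height}
In the next statement it is essential that $F$ is arbitrary. It allows us to
choose the length of the orbit after the height $\nu$ is known.

\begin{proposition}\label{pro:transfer}
For every function $F$ from the positive integers to themselves there is a
constant $\Lambda$, depending only on $F$ and $r$, with the following property.
If $\tau\ge\Lambda d$, then there are
\begin{itemize}
\item positive integers $\nu,t$ with $F(\nu)\,t\le\tau$, and a number
$\mu\ge\tau/4$,
\item an irreducible horizontal curve $V$,
\item polynomials $g_1,\dots,g_i\in I(V)\cap R_t$, with $i\le r$, and
$P\in\C[x,y]$,
\end{itemize}
such that:
\begin{enumerate}
\item the contacts of the branches $v\in V$ with $\rho(v)\ge\mu$ add up to at
least $\frac{\tau}{4}\deg V$;
\item $\ord P(f)\le\nu\mu$;
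\item $P(u)=0$ for every branch $u$ with $\rho(u)\ge\mu/2$ and
$g_1(u)=\dots=g_i(u)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $c_0=4^NN!$ and $C_1=(2c_0)^N$. Define $\lambda_0=9$ and
\[
 \nu_k=NC_1(2\lambda_k)^r,\qquad
 \lambda_{k+1}=\max\big(\lambda_k,F(\nu_k)\big),\qquad\Lambda=\lambda_r .
\]

\textbf{The curve.} Choose $V$ with $I(V)\cap R_d\ne0$ and
$e(V)\ge\frac\tau2\deg V$. It is horizontal, since $\tau>2$. Let $\mu$ be a
weighted median of the positive contacts of its branches. That is, the branches
with $0<\rho(v)\le\mu$ contribute at least $e(V)/2$ to $e(V)$, and so do those
with $\rho(v)\ge\mu$. This gives (1). As $V$ has at most $\deg V$ branches, it
also gives $\mu\ge\tau/4>1$.

Write $I_a=I(V)\cap R_a$ and $H=H_V$. We claim that
\begin{equation}\label{eq:gap}
 a<\tau/8,\quad Q\in R_a,\quad\ord Q(f)\ge\mu/2
 \quad\Longrightarrow\quad Q\in I_a .
\end{equation}
Indeed, \eqref{eq:lip} gives $\ord Q(v)\ge\rho(v)/2$ for the branches with
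$0<\rho(v)\le\mu$. These orders add up to at least $e(V)/4>a\deg V$, so $Q$
vanishes on $V$ by \eqref{eq:liouville}. The condition $\ord Q(f)\ge\mu/2$
consists of $\lceil\mu/2\rceil$ linear equations. Hence
\begin{equation}\label{eq:Hmu}
 H(a)\le\mu\qquad\text{for }a<\tau/8 .
\end{equation}

\textbf{Near components.} Call an irreducible variety \emph{near} if it
contains a branch of contact at least $\mu/2$. Let $\dim(b)$ be the largest
dimension of a near component of the zero set of $I_b$. This function is
nonincreasing. It is at least $1$, because $V$ is near. Moreover $\dim(0)=N$
and $\dim(d)\le r$.

Let $b<\tau/8$, and let $W$ be a near component of the zero set of $I_b$. By
\eqref{eq:lip}, every element of $I(W)$ has order at least $\mu/2$ at $f$. So
\eqref{eq:gap} gives $I(W)\cap R_a=I_a$, and $H_W(a)=H(a)$, for all $a\le b$.
Lemma \ref{lem:growth} now yields
\begin{equation}\label{eq:grow}
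 H(b)\ge c_0^{-1}(b/a)^{\dim(b)}H(a)\qquad\text{for }1\le a\le b<\tau/8 .
\end{equation}

\textbf{A range of constant dimension.} Put
$t_k=\lfloor\tau/\lambda_k\rfloor$, so that
$\tau/8>t_0\ge\dots\ge t_r\ge d$. The $r+1$ numbers $\dim(t_k)$ form a monotone
sequence in $\{1,\dots,r\}$. Thus $\dim(t_k)=\dim(t_{k+1})=m$ for some $k<r$.
Set
\[
 \nu=\nu_k,\qquad t=t_{k+1},\qquad i=N-m .
\]
Then $F(\nu)t\le\tau$ and $1\le i\le r$. For $1\le l\le i$, let $b_l$ be the
least integer with $\dim(b_l)\le N-l$. We have $1\le b_1\le\dots\le b_i\le t$
and $b_1\le d$.

Put $a_0=1$, $a_l=\max(b_l-1,1)$ for $1\le l\le i$, and $a_{i+1}=t_k$. For
$0\le l\le i$, either $a_l=a_{l+1}$ or $\dim(a_{l+1})\ge N-l$. In both cases
$H(a_{l+1})\ge c_0^{-1}(a_{l+1}/a_l)^{N-l}H(a_l)$, by \eqref{eq:grow}. We
multiply these inequalities. We have $a_l\ge b_l/2$, and $H(1)\ge\omega$
because $V$ is horizontal. With \eqref{eq:Hmu}, we obtain
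\begin{equation}\label{eq:product}
 \omega\,b_1\cdots b_i\;t_k^{\,m}\le C_1H(t_k)\le C_1\mu .
\end{equation}

\textbf{The polynomials.} We choose $g_l\in I_{b_l}$ successively, so that all
near components of $\{g_1=\dots=g_l=0\}$ have dimension $N-l$. This is
possible. By the definition of $b_l$, no near component of
$\{g_1=\dots=g_{l-1}=0\}$ lies in the zero set of $I_{b_l}$, so a general $g_l$
vanishes on none of them. Each new near component is a component of the
intersection of $\{g_l=0\}$ with a previous near component.

By B\'ezout's theorem, the degrees of the near components $W$ of
$\{g_1=\dots=g_i=0\}$ add up to at most $N\omega b_1\cdots b_i$. They have
dimension $m$, and $0\neq g_1\in R_d$ vanishes on them. Let $P$ be the product
of the polynomials that Lemma \ref{lem:kleiman} attaches to them. Then (3)
holds. Finally $\tau\le2\lambda_kt_k$, so \eqref{eq:product} gives
\[
 \ord P(f)\le\tau^mN\omega\,b_1\cdots b_i\le NC_1(2\lambda_k)^m\mu\le\nu\mu .
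 \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
With the constants of Lemma \ref{lem:T} and Proposition \ref{pro:descent},
choose an integer
\[
 F(\nu)\ge\max\big(4\mu_0(\nu),\ 9r\kappa(\nu)\,C_0^{\kappa(\nu)}\big).
\]
Let $\Lambda$ be given by Proposition \ref{pro:transfer}. It depends neither on
$\omega$ nor on $d$. We show that $\tau<\Lambda d$.

Assume the contrary, and take $\nu,t,\mu,V,g_l,P$ as in that proposition. Write
$\kappa=\kappa(\nu)$. We have $\mu\ge F(\nu)/4\ge\mu_0(\nu)\ge2(\kappa+1)c$.
Let $\Sigma$ be the set of branches $v\in V$ with $\rho(v)\ge\mu$. By Lemma
\ref{lem:T}, for $j\le\kappa$ the map $T^j$ is defined and injective on
$\Sigma$, and
\[
 \rho(T^jv)\ge\rho(v)-jc\ge\rho(v)/2\ge\mu/2 .
\]
Moreover $T^j\Sigma$ lies on a horizontal curve of degree at most
$C_0^{\,j}\deg V$.

Let $v\in\Sigma$. As $g_l(v)=0$, inequality \eqref{eq:lip} gives
$\ord g_l(f)\ge\rho(v)$, and then $\ord g_l(T^jv)\ge\rho(v)/2$. Thus, by
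\eqref{eq:liouville},
\[
 \sum_{v\in\Sigma,\ g_l(T^jv)\ne0}\rho(v)\le2\,t\,C_0^{\,j}\deg V .
\]
Summed over $1\le l\le i$ and $1\le j\le\kappa$, the right hand sides are at
most
\[
 2r\kappa\,C_0^{\kappa}\,t\deg V\le\tfrac29\,\tau\deg V<\tfrac14\,\tau\deg V .
\]
By item (1) of Proposition \ref{pro:transfer}, some $v\in\Sigma$ therefore
satisfies $g_l(T^jv)=0$ for all $l$ and all $0\le j\le\kappa$. By item (3),
$P(T^jv)=0$ for all these $j$. By item (2), this contradicts Proposition
\ref{pro:descent}. \qed

\section{Multiplicity and contact}
We now pass from curves to polynomials.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume first that $f$ is a $\sigma$-basis. Put $d=d_y+1$ and
$\omega=\lceil(d_x+1)/d\rceil$. Then $Q\in R_d$ and $\omega d\le d_x+d_y+1$.
Factor $Q=\prod Q_l^{n_l}$ into irreducible polynomials, and let
$W_l=\{Q_l=0\}$, which has dimension $r$. Since $I(W_l)=(Q_l)$, Lemma
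\ref{lem:kleiman} gives $\ord Q_l(f)\le\tau^r\deg W_l$. By Theorem \ref{thm:B},
\[
 \ord Q(f)\le\tau^r\sum n_l\deg W_l\le(Cd)^r\,N\omega d
 \le NC^r(d_x+d_y+1)(d_y+1)^r .
\]

In the general case, choose a transcendence basis among the $\sigma^jf_i$ and
subtract its constant terms. If $r\ge1$, the result is a $\sigma$-basis $g$. If
$r=0$, then $g$ is empty, and the estimate is trivial for the elements of
$\C[x,g]=\C[x]$.

Choose a nonzero $a\in\C[x,g]$ such that all the $af_i$ are integral over
$\C[x,g]$. Then $a^{d_y}Q(x,f)$ is integral too. Its norm $\widetilde Q$ from
$\C(x,g,f)$ to $\C(x,g)$ is a nonzero element of $\C[x,g]$. Its conjugates in
$\K$ are integral over $\C[[x]]$, so they have nonnegative order. Hence
\[
 \ord Q(x,f)\le\ord\widetilde Q .
\]

The degree in $x$ and the total degree in $g$ are opposites of valuations of
$\C(x,g)$. Extend them to a normal closure of $\C(x,g,f)$. For a constant $C'$
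independent of $Q$, each conjugate of $a^{d_y}Q(x,f)$ has degree at most
$d_x+C'd_y$ in $x$ and at most $C'd_y$ in $g$. The number of conjugates is
bounded, so the estimate for $\widetilde Q$ gives the one for $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
By \eqref{eq:system}, the field $\C(x,f)$ is stable under $\sigma$. Its
transcendence degree $r$ over $\C(x)$ is at most $n$. So the $f_i$ are
$\sigma$-algebraic, and Theorem \ref{thm:A} applies with this $r$.
\end{proof}

\end{document}
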